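\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^{n-1}}
\def\dd{\mathcal{D}}
\def\eps{\varepsilon}
\def\d{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Uniqueness in the covariogram problem]{Uniqueness results for the covariogram problem of convex bodies with a curvature function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the phase retrieval problem for the indicator function of a convex body $K\subset\R^n$, known as Matheron's covariogram problem. We show that, in every dimension, a body of class $C^2_+$ is determined by the modulus of its Fourier transform among \emph{all} convex bodies, up to translation and reflection. More generally, this holds whenever the surface area measure of $K$ is absolutely continuous, and whenever its absolutely continuous part is not even. The earlier result for smooth bodies in dimension $n\geq3$ required both competing bodies to have at least eight derivatives. The proof shows that zero-flipping cannot be rare on a set of lines of positive measure unless it leaves the body unchanged.
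\end{abstract}

\maketitle

\section{Introduction}

A diffraction experiment records the modulus of a Fourier transform and loses its phase. This leaves far too many solutions, so the unknown has to be restricted to some class. One of the most natural choices is to assume that the object is homogeneous and convex. The unknown is then the indicator function of a \emph{convex body} $K\subset\R^n$, that is, a compact convex set with non-empty interior. Knowing $|\widehat{\mathbf 1_K}|$ amounts to knowing the \emph{covariogram}
$$
g_K(x)=\vol\bigl(K\cap(K+x)\bigr),\qquad x\in\R^n,
$$
whose Fourier transform is $|\widehat{\mathbf 1_K}|^2$. Translating $K$, or replacing it by $-K$, does not change $g_K$. The question whether these are the only ambiguities goes back to Matheron \cite{M2}.

\begin{problem}[Covariogram Problem]\label{pb}\ \\
Let $n\geq2$, let $\dd$ be a class of convex bodies in $\R^n$, and let $K,H$ be convex bodies with $g_H=g_K$. Must $H$ be a translate of $K$ or of $-K$
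\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item without further assumptions?
\item when $K\in\dd$?
\item when both $K$ and $H$ are in $\dd$?
\end{enumerate}
When the conclusion holds for a given $K$ and every convex body $H$, we say that $K$ is \emph{determined by its covariogram}.
\end{problem}

In the plane, Bianchi, Segala and Vol\v ci\v c \cite{BSV} treated the class $C^2_+$ of bodies with $C^2$ boundary and positive Gauss curvature. Averkov and Bianchi \cite{AB} then answered (i) positively. For $n\geq4$ the answer to (i) is negative, as Bianchi \cite{B1} showed by means of Cartesian products. Three-dimensional polytopes are determined \cite{B2}, and so are most convex bodies in the sense of Baire \cite{GSW}. We refer to \cite{B4} for a survey.

For smooth bodies in dimension $n\geq 3$, the best result we know of is due to Bianchi \cite{B3}. It answers (iii) for the class $C^{r(n)}_+$, where $r(n)\geq8$ and $r(n)$ grows like $n/2$. The proof relies on Kobayashi's description \cite{Ko} of the complex zeros of $\widehat{\mathbf 1_K}$ near infinity. These zeros form analytic sheets, which are followed from one direction to another, and this is what consumes derivatives. To our knowledge the case of $C^2_+$ bodies has remained open for every $n\geq3$.

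We settle this case in all dimensions, in the stronger form (ii). Write the surface area measure of $K$ as $S_K=f_K\d u+S_K^s$, with $S_K^s$ singular. We prove in Theorem \ref{th:main} that \emph{$K$ is determined by its covariogram if $S_K^s=0$, and also if $f_K$ is not even}. Nothing is assumed on the convex body $H$. In the second case no smoothness is assumed on $K$ either.

Our starting point is the way Jaming \cite[Theorem 3.3 and Section 3.3.2]{Ja} handles phase retrieval for entire functions. Equality of moduli extends to an identity between entire functions, and the common zeros are cancelled. What remains are the \emph{flipped} zeros, a phenomenon that goes back to Walther \cite{Wa}. One then shows that information carried by a few lines through the origin leaves no room for them. In \cite{Ja} there are two lines, and the obstruction is an irrational rotation. Here the lines have directions in a set of positive measure, and the obstruction is an inequality of Sibony and Wong \cite{SW}. We therefore never follow a zero from one direction to another. It is enough to count zeros, and for this an asymptotic formula in quadratic mean suffices. We prove such a formula for every convex body.

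\medskip

The plan is the following. Section \ref{sec:models} recalls where the problem arises. Section \ref{sec:prel} gathers the tools from convexity and complex analysis, and describes zero-flipping. In Section \ref{sec:flip} we show that if few zeros are flipped on enough lines, then the two bodies are translates. Section \ref{sec:rec} verifies this criterion and contains the main theorem.

\section{Models behind the Covariogram Problem}\label{sec:models}

\subsection{Diffraction by a homogeneous particle}
In the Born approximation, a particle of constant density occupying $K\subset\R^3$ scatters an intensity proportional to $|\widehat{\mathbf 1_K}(\xi)|^2$, where $\xi$ is the momentum transfer. Problem \ref{pb} asks whether this pattern reveals the shape of the particle. The same question occurs in higher dimensions for quasicrystals, whose diffraction depends on the window of the cut-and-project scheme through its covariogram \cite{BG}.

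\subsection{Random points and chords}
If $X,Y$ are independent and uniformly distributed in $K$, then $X-Y$ has density $g_K/\vol(K)^2$. Adler and Pyke \cite{AP} asked whether this law determines $K$. The covariogram also encodes the distribution of the lengths of the chords of $K$ in each direction, which is why it is used in stereology \cite{M1}.

\section{Preliminaries}\label{sec:prel}

Throughout, $\nu=(n+1)/2$, $\mathrm du$ is the Lebesgue measure on $\Sp$, and all bodies lie in a ball of radius $R$ centred at $0$. We work with the Laplace transform
$$
L_K(\zeta)=\int_Ke^{\zeta\cdot x}\d x,\qquad\zeta\in\C^n,
$$
where the dot product is bilinear. It is an entire function, and
\begin{equation}\label{eq:lap}
\int_{\R^n}g_K(x)e^{\zeta\cdot x}\d x=L_K(\zeta)L_K(-\zeta).
\end{equation}

\subsection{Some facts on convex bodies}
Let $h_K$ be the support function of $K$ and $w_K(u)=h_K(u)+h_K(-u)$ its width. We set
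$$
a_K=\bigl((2\pi)^{n-1}f_K\bigr)^{1/2}\in L^2(\Sp).
$$
The following facts are classical. See \cite{Sch}, and also \cite{Hug} for (C2) and \cite{M1} for (C3).

\begin{enumerate}
\item[(C1)] The measure $S_K$ determines $K$ up to translation. In particular, if $S_K$ is even, then $K$ is centrally symmetric.

\item[(C2)] (Aleksandrov) For almost every $u\in\Sp$, $h_K$ is differentiable at $u$ and there is a positive semi-definite operator $A_u$ on $u^\perp$ such that $\det A_u=f_K(u)$ and
$$
h_K(u+y)=h_K(u)+\nabla h_K(u)\cdot y+\tfrac12A_uy\cdot y+o(|y|^2),\qquad y\in u^\perp .
$$

\item[(C3)] (Matheron) For $x\in\R^n$ and $\rho>0$,
$$
0\leq\rho\bigl(g_K(0)-g_K(x/\rho)\bigr)\leq\frac12\int_{\Sp}|x\cdot v|\d S_K(v),
$$
and the middle term tends to the right-hand side as $\rho\to+\infty$.

\item[(C4)] The covariogram gives $\vol K=g_K(0)$ and $K-K=\operatorname{supp}g_K$, hence $w_K$. By the equality case of the Brunn--Minkowski inequality, $K$ is centrally symmetric exactly when $\vol(K-K)=2^n\vol K$. It is then a translate of $\frac12(K-K)$. Thus centrally symmetric bodies are determined by their covariogram.
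\end{enumerate}

Let $\sigma_u(s)$ be the $(n-1)$-dimensional volume of $\{x\in K:x\cdot u=h_K(u)-s\}$. Then
\begin{equation}\label{eq:slice}
L_K(zu)=e^{zh_K(u)}\int_0^\infty\sigma_u(s)e^{-zs}\d s,\qquad z\in\C .
\end{equation}

\begin{lemma}\label{lem:section}
For almost every $u\in\Sp$, the quantity $C_u=\sup_{s>0}s^{1-\nu}\sigma_u(s)$ is finite and
\begin{equation}\label{eq:tauber}
\lim_{s\to0^+}s^{1-\nu}\sigma_u(s)=\frac{a_K(u)}{\Gamma(\nu)},\qquad
\lim_{r\to+\infty}r^\nu e^{-rh_K(u)}L_K(ru)=a_K(u).
\end{equation}
\end{lemma}

\begin{proof}
Take $u$ as in (C2), and translate $K$ so that $\nabla h_K(u)=0$, hence $h_K(u)=0$. For $0<s<w_K(u)$ let $Q_s=\{x\in u^\perp:\sqrt s\,x-su\in K\}$, so that $s^{1-\nu}\sigma_u(s)=\vol_{n-1}Q_s$. By Lagrange duality, for $y\in u^\perp$,
$$
h_{Q_s}(y)=\inf_{\lambda\in\R}\Bigl(s^{-1/2}h_K\bigl(y+\lambda s^{-1/2}u\bigr)+\lambda\Bigr).
$$
The expression in brackets is convex in $\lambda$. For $\lambda>0$ it equals $\lambda s^{-1}h_K(u+\sqrt s\,y/\lambda)+\lambda$, which tends to $A_uy\cdot y/(2\lambda)+\lambda$ as $s\to0$.

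If $A_uy\cdot y>0$, this limit has a strict minimum in $(0,\infty)$, and convexity gives $h_{Q_s}(y)\to(2A_uy\cdot y)^{1/2}$. If $A_uy\cdot y=0$, then $\limsup h_{Q_s}(\pm y)\leq0$. Since $h_{Q_s}(y)+h_{Q_s}(-y)\geq0$, the same conclusion holds. Hence $Q_s$ converges in the Hausdorff metric to the image of the unit ball of $u^\perp$ under $(2A_u)^{1/2}$. This image has volume $a_K(u)/\Gamma(\nu)$, which is the first limit. As $\sigma_u$ is bounded, $C_u$ is finite. The second limit follows from \eqref{eq:slice} by dominated convergence.
\end{proof}

\subsection{Some facts from potential theory}
We will use three standard results.

\begin{enumerate}
\item[(P1)] \cite[Theorem 4.1.9]{Ho} Let $(p_k)$ be subharmonic on $\R^m$, locally uniformly bounded above, and bounded below at one point. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $p$, and along this subsequence $\limsup p_k\leq p$ everywhere.

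\item[(P2)] \cite[Section 2.2]{JP} If $\Omega\subset\C^n$ is a balanced pseudoconvex domain with Minkowski functional $m$, then $\log m$ is plurisubharmonic or identically $-\infty$.

\item[(P3)] \cite[Chapter 5]{Kl} Let $X\subset\R^n$ be bounded and of positive Lebesgue measure. Then $X$ is not pluripolar in $\C^n$. Consequently there is $C_X$ such that $p\leq C_X$ on the unit ball of $\C^n$ for every plurisubharmonic $p$ with $p\leq0$ on $X$ and $p(\zeta)\leq\log^+|\zeta|+O(1)$.
\end{enumerate}

The next lemma is a special case of the inequality of Sibony and Wong \cite{SW}. We include its proof.

\begin{lemma}\label{lem:SW}
Let $E\subset\Sp$ have positive measure. There is $\theta>0$ such that, for every $r>0$ and every plurisubharmonic function $\Psi$ on $\C^n$ that is invariant under $\zeta\mapsto e^{i\alpha}\zeta$, $\alpha\in\R$,
$$
\sup_{|\zeta|\leq\theta r}\Psi(\zeta)\leq\sup_{u\in E}\Psi(ru).
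$$
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Let $b>\sup_E\Psi$ and $\Omega=\{\Psi<b\}$. On each complex line through $0$, $\Psi$ is radial and subharmonic, hence non-decreasing in the radius. So $\Omega$ is a balanced pseudoconvex domain containing $X=\{tu:0\leq t\leq1,\ u\in E\}$. Its Minkowski functional satisfies $m\leq1$ on $X$ and $m(\zeta)=O(|\zeta|)$. By (P2) and (P3), $m(\zeta)\leq e^{C_X}|\zeta|$. Thus $\Psi<b$ on $\{|\zeta|<e^{-C_X}\}$, and any $\theta<e^{-C_X}$ will do.
\end{proof}

\subsection{Zero-flipping for two bodies with the same covariogram}\label{sec:B}
Assume that $g_H=g_K$. By \eqref{eq:lap}, the meromorphic function $L_K/L_H$ is changed into its reciprocal by $\zeta\mapsto-\zeta$. Write its divisor as $D_+-D_-$, where $D_\pm$ are effective and have no common component. Then $D_-$ is the reflection of $D_+$ in the origin. Every divisor on $\C^n$ is principal and $L_K(0)\neq0$, so there is an entire function $B$ with divisor $D_+$ and $B(0)=1$.

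We call the zeros of $B$ the \emph{flipped zeros}. Factorisations of this kind are classical in multidimensional phase retrieval, see \cite{BN,B3}. By construction:
\begin{enumerate}
\item[(Z1)] $B(\zeta)$ divides both $L_K(\zeta)$ and $L_H(-\zeta)$;
\item[(Z2)] $L_K(\zeta)/B(\zeta)$ and $L_H(\zeta)/B(-\zeta)$ are entire functions with the same divisor.
\end{enumerate}

For $u\in\Sp$, let $n_B(r,u)$ be the number of zeros of $z\mapsto B(zu)$ in $\{|z|\leq r\}$. Let $n_K^+(r,u)$ be the number of zeros of $z\mapsto L_K(zu)$ in the half-disc $\{|z|\leq r,\ \Re z\geq0\}$. Zeros are always counted with multiplicity. Separating the zeros of $B(zu)$ according to the sign of $\Re z$, we get from (Z1) that
\begin{equation}\label{eq:halves}
n_B(r,u)\leq n_K^+(r,u)+n_H^+(r,u).
\end{equation}
Moreover $|L_K(zu)|\leq L_K(0)e^{R|z|}$, so (Z1) and Jensen's formula give
\begin{equation}\label{eq:crude}
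n_B(r,u)\leq eRr .
\end{equation}

\section{Reconstruction when few zeros are flipped on a set of lines}\label{sec:flip}

\begin{theorem}\label{th:flip}
Let $K,H$ be convex bodies with $g_H=g_K$, and let $B$ be as in Section \ref{sec:B}. Assume that there are a set $E\subset\Sp$ of positive measure and a sequence $r_k\to+\infty$ such that $n_B(r_k,u)=o(r_k)$ for every $u\in E$. Then $H$ is a translate of $K$.
\end{theorem}

\begin{proof}
We first show that flipped zeros are rare on all complex lines through $0$. The function
$$
\Psi(\zeta)=\frac1{2\pi}\int_0^{2\pi}\log|B(e^{i\alpha}\zeta)|\d\alpha
$$
is plurisubharmonic, non-negative and invariant under $\zeta\mapsto e^{i\alpha}\zeta$. By Jensen's formula and \eqref{eq:crude}, for $0<\eps<1$,
$$
\Psi(r_ku)=\int_0^{r_k}\frac{n_B(t,u)}t\d t\leq eR\,\eps r_k+n_B(r_k,u)\log\frac1\eps .
$$
Hence $\Psi(r_ku)/r_k\to0$ on $E$. By Egorov's theorem the convergence is uniform on a subset of positive measure. Lemma \ref{lem:SW} then provides $\theta>0$ such that
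\begin{equation}\label{eq:small}
\sup_{|\zeta|\leq\theta}\frac{\Psi(r_k\zeta)}{r_k}\longrightarrow0 .
\end{equation}

Next we rescale. Consider the subharmonic functions on $\C^n=\R^{2n}$
$$
p_k(\zeta)=\frac{\log|L_K(r_k\zeta)|}{r_k},\quad
q_k(\zeta)=\frac{\log|L_H(r_k\zeta)|}{r_k},\quad
b_k(\zeta)=\frac{\log|B(r_k\zeta)|}{r_k}.
$$
We have $b_k(0)=0$. The mean of $b_k$ over $\{|\zeta|=\theta\}$ equals that of $\Psi(r_k\,\cdot)/r_k$, so it tends to $0$ by \eqref{eq:small}. By Jensen's formula in $\R^{2n}$, the mass of the positive measure $\Delta b_k$ in the ball $U=\{|\zeta|<\theta/2\}$ tends to $0$. According to (Z2), $\Delta(p_k-q_k)$ is the difference of $\Delta b_k$ and its reflection in the origin. Therefore
\begin{equation}\label{eq:harm}
\Delta(p_k-q_k)\longrightarrow0\quad\text{in the sense of distributions on }U .
\end{equation}

On the other hand,
$$
p_k(\zeta)\leq h_K(\Re\zeta)+\frac{\log\vol K}{r_k},\qquad\text{and}\qquad p_k(x)\to h_K(x)\ \text{ for }x\in\R^n .
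$$
By (P1), after passing to a subsequence, $p_k$ converges in $L^1_{\rm loc}$ to a subharmonic function $p$ with $p\geq h_K$ on $\R^n$. The inequality $p(\zeta)\leq h_K(\Re\zeta)$ holds almost everywhere. It thus holds everywhere, by the sub-mean value property and the continuity of $h_K$. Hence $p=h_K$ on $\R^n$. In the same way we may assume that $q_k\to q$, where $q$ is subharmonic and $q=h_H$ on $\R^n$.

By \eqref{eq:harm} and Weyl's lemma, $p=q+\ell$ almost everywhere in $U$, with $\ell$ harmonic. Two subharmonic functions that agree almost everywhere are equal, so $h_K-h_H=\ell$ on $U\cap\R^n$. Thus $h_K-h_H$ is differentiable at $0$. Being positively homogeneous of degree one, it is linear. This means that $K$ is a translate of $H$.
\end{proof}

\begin{remark}
The passage from a Fourier--Laplace transform to its rescaled subharmonic limits is the one used by H\"ormander \cite[Chapter 16]{Ho} in the study of supports of convolutions. Note that no bound on the growth of $B$ is needed.
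\end{remark}

\section{Reconstruction of a convex body from its covariogram}\label{sec:rec}

\subsection{Asymptotics of the Laplace transform in quadratic mean}
For $z\in\C$ and $u\in\Sp$, let
$$
M_K(z,u)=e^{-i\pi\nu/2}a_K(u)e^{zh_K(u)}+e^{i\pi\nu/2}a_K(-u)e^{-zh_K(-u)} .
$$
When $K$ is very smooth and positively curved, stationary phase gives $y^\nu L_K(iyu)=M_K(iy,u)+o(1)$ as $y\to+\infty$ \cite{He}. For a general body this fails pointwise, although the order $y^{-\nu}$ is known to persist on average \cite{BHI}. We show that the formula itself persists on average, away from the singular part of $S_K$.

\begin{definition}
A set $E\subset\Sp$ is \emph{admissible} for $K$ if it is compact and $S_K^s\bigl(E\cup(-E)\bigr)=0$.
\end{definition}

Singular measures are carried by null sets. So, given two bodies, every set of positive measure contains a set of positive measure that is admissible for both.

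For $r>0$, let $P_r(y)=\dfrac2\pi\dfrac r{r^2+y^2}$, a probability density on $(0,\infty)$.

\begin{proposition}\label{prop:mean}
Let $K$ be a convex body, let $E$ be admissible for $K$, and let $\tau\in\R$. Set
$$
\delta_\tau(y,u)=y^\nu L_K\bigl((\tau+iy)u\bigr)-M_K(\tau+iy,u).
$$
Then
\begin{equation}\label{eq:dyadic}
\lim_{\rho\to+\infty}\int_E\int_1^2|\delta_\tau(\rho t,u)|^2\d t\d u=0
\end{equation}
and
\begin{equation}\label{eq:poisson}
\lim_{r\to+\infty}\int_E\int_0^\infty|\delta_\tau(y,u)|^2P_r(y)\d y\d u=0 .
\end{equation}
\end{proposition}

\begin{proof}
We drop the subscript $K$ and start with $\tau=0$. In $L^2([1,2]\times E)$, consider
$$
X_\rho(t,u)=(\rho t)^\nu L(i\rho tu),\qquad Y_\rho(t,u)=M(i\rho t,u),
$$
and let $I=\int_E\bigl(a(u)^2+a(-u)^2\bigr)\d u$. We need two facts.

\medskip
\noindent{\bf Fact 1.} {\sl $\limsup_{\rho\to\infty}\|X_\rho\|^2\leq I$.}

\begin{proof}[Proof of Fact 1]
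Let $\Phi\in C_c^\infty(\R^n\setminus\{0\})$ and $\widehat\Phi(x)=\int\Phi(\xi)e^{i\xi\cdot x}\d\xi$, so that $\int\widehat\Phi=0$. By \eqref{eq:lap}, (C3) and dominated convergence,
\begin{align*}
\rho^{n+1}\int|L(i\rho\xi)|^2\Phi(\xi)\d\xi
&=\int\rho\bigl(g(x/\rho)-g(0)\bigr)\widehat\Phi(x)\d x\\
&\longrightarrow-\frac12\int_{\Sp}\int|x\cdot v|\,\widehat\Phi(x)\d x\d S(v).
\end{align*}
Insert $|s|=\frac2\pi\int_0^\infty(1-\cos ts)t^{-2}\d t$ and use Fourier inversion. The limit becomes
$$
(2\pi)^{n-1}\int_{\Sp}\int_0^\infty\bigl(\Phi(tv)+\Phi(-tv)\bigr)\frac{\mathrm dt}{t^2}\d S(v).
$$
Now take $\Phi(tu)=t^2\psi(t)\varphi(u)$, with smooth $\psi\geq\mathbf 1_{[1,2]}$ and $\varphi\geq\mathbf 1_E$, and pass to polar coordinates. Letting $\psi$ and $\varphi$ decrease to these indicator functions of compact sets, we obtain
$$
\limsup\|X_\rho\|^2\leq(2\pi)^{n-1}\bigl(S(E)+S(-E)\bigr).
$$
The right-hand side is $I$, because $E$ is admissible.
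\end{proof}

\noindent{\bf Fact 2.} {\sl Weakly in $L^2([1,2]\times E)$,
$$
e^{-i\rho th(u)}X_\rho\rightharpoonup e^{-i\pi\nu/2}a(u),\qquad e^{i\rho th(-u)}X_\rho\rightharpoonup e^{i\pi\nu/2}a(-u).
$$}

\begin{proof}[Proof of Fact 2]
By Fact 1 it is enough to test against functions $\psi(t)\varphi(u)$, where $\psi\in C_c^\infty(1,2)$, $\varphi$ is bounded, and $C_u$ is bounded on $\{\varphi\neq0\}$. Let $\Theta(s)=\int\psi(t)t^\nu e^{-its}\d t$, a Schwartz function. By \eqref{eq:slice} and Lemma \ref{lem:section}, for almost every $u$,
\begin{align*}
\int\psi(t)e^{-i\rho th(u)}X_\rho(t,u)\d t
&=\int_0^\infty\rho^{\nu-1}\sigma_u(s/\rho)\Theta(s)\d s\\
&\longrightarrow\frac{a(u)}{\Gamma(\nu)}\int_0^\infty s^{\nu-1}\Theta(s)\d s
=e^{-i\pi\nu/2}a(u)\int\psi(t)\d t .
\end{align*}
The last equality follows by inserting $e^{-\eps s}$ and letting $\eps\to0$. The left-hand side is $O(C_u)$, so we may integrate against $\varphi$. This proves the first limit. The second is the first one applied to $-E$, since $X_\rho(t,u)=\overline{X_\rho(t,-u)}$.
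\end{proof}

Fact 2 gives $\langle X_\rho,Y_\rho\rangle\to I$. Also $\|Y_\rho\|^2\to I$, because $w$ is bounded below and thus $\int_1^2e^{i\rho tw(u)}\d t=O(1/\rho)$. With Fact 1,
$$
\limsup\|X_\rho-Y_\rho\|^2\leq I-2I+I=0,
$$
which is \eqref{eq:dyadic} for $\tau=0$.

For general $\tau$, choose a Schwartz function $\kappa$ with $\int\kappa(\eta)e^{-i\eta s}\d\eta=e^{\tau s}$ for $|s|\leq R$. As functions of $z$, both $L(zu)$ and $M(z,u)$ are superpositions of exponentials $e^{zs}$ with $|s|\leq R$. Hence
$$
\delta_\tau(y,u)=\int\kappa(\eta)\Bigl[y^\nu L\bigl(i(y-\eta)u\bigr)-M\bigl(i(y-\eta),u\bigr)\Bigr]\d\eta .
$$
Let $y=\rho t\in[\rho,2\rho]$ with $\rho\geq4$. The bracket is $O\bigl(\rho^\nu+a(u)+a(-u)\bigr)$. Since $\kappa$ decays rapidly, the contribution of $|\eta|>\sqrt\rho$ tends to $0$ in $L^2([1,2]\times E)$. For $|\eta|\leq\sqrt\rho$ we have $y-\eta\in[\rho/2,4\rho]$, and the bracket equals
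$$
\bigl(1+O(\rho^{-1/2})\bigr)\delta_0(y-\eta,u)+O(\rho^{-1/2})\bigl(a(u)+a(-u)\bigr).
$$
By the case $\tau=0$, this tends to $0$ in $L^2([1,2]\times E)$, uniformly in $\eta$. Minkowski's inequality now gives \eqref{eq:dyadic}.

Finally, the function $y\mapsto\int_E|\delta_\tau(y,u)|^2\d u$ is locally bounded. By \eqref{eq:dyadic}, its mean over $[0,T]$ tends to $0$ as $T\to\infty$. Since $P_r\leq Cr^{-1}\sum_{j\geq0}4^{-j}\mathbf 1_{[0,2^jr]}$, we obtain \eqref{eq:poisson}.
\end{proof}

A first consequence is that the covariogram gives the curvatures at opposite points, up to their order. For $C^2_+$ bodies this is known \cite{BSV,B3}.

\begin{corollary}\label{cor:pair}
If $K,H$ are convex bodies with $g_H=g_K$, then for almost every $u\in\Sp$,
$$
\{a_H(u),a_H(-u)\}=\{a_K(u),a_K(-u)\}.
$$
\end{corollary}

\begin{proof}
Let $E$ be admissible for both bodies, and let $w=w_K=w_H$. We have $|L_K|=|L_H|$ on $i\R^n$. By \eqref{eq:dyadic}, $|M_K(i\rho t,u)|^2-|M_H(i\rho t,u)|^2$ tends to $0$ in $L^1([1,2]\times E)$. Now
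$$
|M_K(iy,u)|^2=a_K(u)^2+a_K(-u)^2+2a_K(u)a_K(-u)\cos\bigl(yw(u)-\pi\nu\bigr).
$$
The difference thus has the form $\alpha(u)+\beta(u)\cos(\rho tw(u)-\pi\nu)$. By Fatou's lemma,
$$
\int_E\int_0^{2\pi}|\alpha(u)+\beta(u)\cos s|\d s\d u=0,
$$
so $\alpha=\beta=0$ almost everywhere on $E$. The two pairs of non-negative numbers then have the same product and the same sum of squares. Such sets $E$ exhaust the sphere up to a null set.
\end{proof}

\subsection{Zeros in a half-plane}
When one term of $M_K$ dominates the other, almost all zeros lie on one side of the imaginary axis.

\begin{proposition}\label{prop:half}
Let $E$ be admissible for $K$ and let $0<\tau<1$. Assume that
\begin{equation}\label{eq:dom}
a_K(-u)e^{\tau w_K(u)}<a_K(u)\qquad\text{for }u\in E .
\end{equation}
Then every sequence tending to $+\infty$ has a subsequence $(r_k)$ such that $n_K^+(r_k,u)=o(r_k)$ for almost every $u\in E$.
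\end{proposition}

\begin{proof}
We again drop the subscript $K$. By \eqref{eq:poisson} and the Cauchy--Schwarz inequality, we can choose the subsequence so that, for almost every $u\in E$,
\begin{equation}\label{eq:ae}
\int_0^\infty|\delta_{-\tau}(y,u)|P_{r_k}(y)\d y\longrightarrow0 .
\end{equation}
Fix such a $u$ for which \eqref{eq:tauber} also holds, and set
$$
G(z)=(z+1)^\nu e^{-zh(u)}L(zu),\qquad\Re z\geq-\tau .
$$
By \eqref{eq:slice}, $e^{-zh(u)}L(zu)$ is bounded in this half-plane. The function $\log|z+1|$ is the Poisson integral of its boundary values, and $|G(\bar z)|=|G(z)|$. For $r\geq1$, the Poisson--Jensen inequality at the point $r-\tau$ therefore reads
\begin{equation}\label{eq:PJ}
\sum_j\log\left|\frac{z_j+\tau+r}{z_j+\tau-r}\right|
\leq\int_0^\infty\log|G(-\tau+iy)|\,P_r(y)\d y-\log G(r-\tau),
\end{equation}
where the $z_j$ are the zeros of $G$ in $\{\Re z>-\tau\}$.

All terms of the sum are non-negative. If $\Re z_j\geq0$ and $|z_j|\leq r$, the corresponding term is
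$$
\frac12\log\left(1+\frac{4r(\Re z_j+\tau)}{|z_j+\tau-r|^2}\right)\geq\frac12\log\left(1+\frac\tau r\right)\geq\frac\tau{4r}.
$$
So the left-hand side of \eqref{eq:PJ} is at least $\tau n^+(r,u)/(4r)$. It remains to show that the right-hand side is at most $o(1)$ for $r=r_k$.

Let $\beta=a(-u)e^{\tau w(u)}/a(u)$, so that $\beta<1$ by \eqref{eq:dom}. For $z=-\tau+iy$,
$$
\bigl|e^{-zh(u)}M(z,u)\bigr|=a(u)\bigl|1+\beta e^{i(\pi\nu-w(u)y)}\bigr|\geq a(u)(1-\beta)>0 .
$$
Using $\log(1+x)\leq x$, we get for $y>0$
\begin{align*}
\log|G(-\tau+iy)|\leq{}&\log a(u)+\log\bigl|1+\beta e^{i(\pi\nu-w(u)y)}\bigr|\\
&+\frac{e^{\tau h(u)}}{a(u)(1-\beta)}|\delta_{-\tau}(y,u)|+\frac\nu2\log(1+y^{-2}).
\end{align*}
Integrate against $P_{r_k}$. The second term is bounded and periodic with mean zero, so its integral tends to $0$. The integral of the third term tends to $0$ by \eqref{eq:ae}. The fourth term is in $L^1(0,\infty)$, so its integral is $O(1/r_k)$. Finally, $\log G(r_k-\tau)\to\log a(u)$ by \eqref{eq:tauber}. This completes the proof.
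\end{proof}

\subsection{Reconstruction of bodies with a curvature function}
We are ready for the main result.

\begin{theorem}\label{th:main}
Let $n\geq2$ and let $K\subset\R^n$ be a convex body. Assume that one of the following holds:
\begin{enumerate}
\item $f_K(u)\neq f_K(-u)$ on a set of positive measure;
\item the surface area measure $S_K$ is absolutely continuous.
\end{enumerate}
Then every convex body $H$ with $g_H=g_K$ is a translate of $K$ or of $-K$.
\end{theorem}

\begin{proof}
Assume (1). Then $\{u:a_K(u)>a_K(-u)\}$ has positive measure. Note that $g_{-H}=g_H$ and $a_{-H}(u)=a_H(-u)$. By Corollary \ref{cor:pair}, after replacing $H$ by $-H$ if necessary, we have
$$
a_H(u)=a_K(u)>a_K(-u)=a_H(-u)
$$
on a set of positive measure. Recall that $w_H=w_K$. If $\tau>0$ is small enough, this set contains a set $E$ of positive measure that is admissible for both bodies and on which both satisfy \eqref{eq:dom}.

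Apply Proposition \ref{prop:half} to $K$, and then to $H$ with the sequence just obtained. We find $r_k\to+\infty$ such that
$$
n_K^+(r_k,u)+n_H^+(r_k,u)=o(r_k)\qquad\text{for almost every }u\in E .
$$
By \eqref{eq:halves}, $n_B(r_k,u)=o(r_k)$ for these $u$. Theorem \ref{th:flip} shows that $H$ is a translate of $K$.

If (2) holds and (1) does not, then $S_K$ is even. By (C1) the body $K$ is centrally symmetric, and (C4) concludes.
\end{proof}

\begin{corollary}
Let $K\subset\R^n$ be a convex body with $C^2$ boundary whose Gauss curvature is positive almost everywhere on $\partial K$. Then $K$ is determined by its covariogram. This applies to every body of class $C^2_+$ and to every body with real-analytic boundary.
\end{corollary}

\begin{proof}
The Gauss map is $C^1$, and its Jacobian is the Gauss curvature. By the area formula, the inverse image of a null set is a null subset of $\partial K$. Hence $S_K$ is absolutely continuous. If $\partial K$ is real-analytic, its curvature is an analytic function on a connected manifold and is not identically zero, so it is positive almost everywhere.
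\end{proof}

\begin{remark}
Condition (1) is local. It holds as soon as $\partial K$ is of class $C^2_+$ near two points with opposite normals and different Gauss curvatures, whatever the rest of the boundary is. It also holds for a half-ball. It holds as well for $P+C$, where $P$ is a polytope and $C$ is a $C^2_+$ body without a centre of symmetry, since $f_{P+C}=f_C$ by (C2).
\end{remark}

\begin{remark}
For $n\geq4$ some hypothesis on $K$ is necessary. The bodies $K_1\times K_2$ and $K_1\times(-K_2)$ have the same covariogram, and suitable choices of $K_1,K_2$ give the counterexamples of \cite{B1}. The surface area measure of such a product is carried by two proper subspaces, so that $f_K=0$ almost everywhere.
\end{remark}

\section{Conclusion}

We have shown that, in every dimension, the covariogram determines each $C^2_+$ body among all convex bodies. The same holds for each body whose surface area measure is absolutely continuous or has a non-even density. Two ingredients were used. Flipped zeros that are rare on a set of lines of positive measure cannot change the body. Unequal curvatures at opposite points push almost all zeros into one half-plane, and so make flipped zeros rare.

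We have not settled Problem \ref{pb}(i) for all convex bodies in $\R^3$. Our results do restrict the possible counterexamples, in any dimension. If $g_H=g_K$ and $H$ is not a translate of $\pm K$, then $f_H=f_K$ almost everywhere, this function is even, and neither $S_K^s$ nor $S_H^s$ is even. All the asymmetry of such bodies must therefore lie in the singular parts of their surface area measures.

\begin{thebibliography}{99}

\bibitem{AP} R. J. Adler and R. Pyke, \emph{Problem 91-3}, Inst. Math. Statist. Bull. 20 (1991), 409.

\bibitem{AB} G. Averkov and G. Bianchi, \emph{Confirmation of Matheron's conjecture on the covariogram of a planar convex body}, J. Eur. Math. Soc. 11 (2009), 1187--1202.

\bibitem{BG} M. Baake and U. Grimm, \emph{Homometric model sets and window covariograms}, Z. Krist. 222 (2007), 54--58.

\bibitem{BN} R. Barakat and G. Newsam, \emph{Necessary conditions for a unique solution to two-dimensional phase recovery}, J. Math. Phys. 25 (1984), 3190--3193.

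\bibitem{B1} G. Bianchi, \emph{Matheron's conjecture for the covariogram problem}, J. London Math. Soc. 71 (2005), 203--220.

\bibitem{B2} G. Bianchi, \emph{The covariogram determines three-dimensional convex polytopes}, Adv. Math. 220 (2009), 1771--1808.

\bibitem{B3} G. Bianchi, \emph{The covariogram and Fourier--Laplace transform in $\C^n$}, Proc. London Math. Soc. 113 (2016), 1--23.

\bibitem{B4} G. Bianchi, \emph{The covariogram problem}, in Harmonic Analysis and Convexity, De Gruyter, 2023.

\bibitem{BSV} G. Bianchi, F. Segala and A. Vol\v ci\v c, \emph{The solution of the covariogram problem for plane $C^2_+$ convex bodies}, J. Differential Geom. 60 (2002), 177--198.

\bibitem{BHI} L. Brandolini, S. Hofmann and A. Iosevich, \emph{Sharp rate of average decay of the Fourier transform of a bounded set}, Geom. Funct. Anal. 13 (2003), 671--680.

\bibitem{GSW} P. Goodey, R. Schneider and W. Weil, \emph{On the determination of convex bodies by projection functions}, Bull. London Math. Soc. 29 (1997), 82--88.

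\bibitem{He} C. S. Herz, \emph{Fourier transforms related to convex sets}, Ann. of Math. 75 (1962), 81--92.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I, II}, Springer, 1983.

\bibitem{Hug} D. Hug, \emph{Contributions to affine surface area}, Manuscripta Math. 91 (1996), 283--301.

\bibitem{Ja} Ph. Jaming, \emph{Uniqueness results for the phase retrieval problem of fractional Fourier transforms of variable order}, arXiv preprint, September 2010.

\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Extension of Holomorphic Functions}, De Gruyter, 2000.

\bibitem{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem{Ko} T. Kobayashi, \emph{Asymptotic behaviour of the null variety for a convex domain in a non-positively curved space form}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 36 (1989), 389--478.

\bibitem{M1} G. Matheron, \emph{Random Sets and Integral Geometry}, Wiley, 1975.

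\bibitem{M2} G. Matheron, \emph{Le covariogramme g\'eom\'etrique des compacts convexes de $\R^2$}, Technical report, Centre de G\'eostatistique, \'Ecole des Mines de Paris, 1986.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{SW} N. Sibony and P.-M. Wong, \emph{Some results on global analytic sets}, S\'eminaire Lelong--Skoda 1978/79, Lecture Notes in Math. 822, Springer, 1980, 221--237.

\bibitem{Wa} A. Walther, \emph{The question of phase retrieval in optics}, Optica Acta 10 (1963), 41--49.

\end{thebibliography}

\end{document}
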